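# The Fisher–Hartwig expansion for block Toeplitz determinants, to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain the complete asymptotic expansion of block Toeplitz determinants whose symbols have finitely many root and jump singularities. The exponents are restricted only by integrability. The expansion is a sum over a lattice of branches. For diagonalizable exponents, the leading coefficient of each branch is a product of Barnes functions times a renormalized Szegő–Widom constant. This gives block versions of the Fisher–Hartwig and Basor–Tracy formulas. For scalar symbols it proves the conjectured all-orders Fisher–Hartwig expansion. For piecewise constant symbols the renormalized constant is, up to an elementary factor, a product of two Schlesinger tau functions.

## 1. Introduction

### 1.1 Known results

For an integrable $N\times N$ function $\varphi$ on the unit circle $\mathbb T$, let $T_n(\varphi)=(\varphi_{x-y})_{x,y=0}^{n-1}$ and $D_n(\varphi)=\det T_n(\varphi)$. A *loop* is a $C^\infty$ map $\mathbb T\to GL_N(\mathbb C)$. Its *index* is the winding number of its determinant. For a loop $\psi$ of index zero, the Szegő–Widom theorem [W76] says that
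$$\frac{D_n(\psi)}{g(\psi)^n}\to W(\psi):=\det T(\psi)T(\psi^{-1}),\qquad g(\psi):=\exp\int_0^{2\pi}\log\det\psi\,\frac{d\theta}{2\pi}.$$
Cafasso [C] showed that Gelfand–Dickey tau functions are constants $W(\psi)$. This was extended to isomonodromic tau functions in [CGL]. The present paper concerns singular symbols, for which the best previous results known to me are as follows.

**Scalar symbols.** The leading Fisher–Hartwig asymptotics were proved in increasing generality by Widom [W73], Basor [B78], Böttcher–Silbermann [BS85] and Ehrhardt [E]. Deift, Its and Krasovsky [DIK] proved the non-degenerate case of the Basor–Tracy conjecture [BT], in which several branches contribute to the leading order. It has been conjectured that the full expansion is a sum over all branches, each carrying a series in $1/n$ (see [K, IAC, IA]). Ivanov and Abanov [IA] checked this to tenth order for the sine-kernel symbol. They list its proof as an open problem, even for that symbol.

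**Matrix symbols.** Basor, Ehrhardt and Virtanen [BEV] found the leading term for pure jumps with exponents $|\operatorname{Re}\beta|<1/2$. They describe the block analogues of the theorems in [E] and [DIK] as "currently out of reach". They also leave open how to treat zeros and poles.

### 1.2 Block Fisher–Hartwig symbols

Fix distinct points $z_1,\dots,z_J\in\mathbb T$, with $J\ge1$. For each $j$ let $\boldsymbol\gamma_j,\boldsymbol\delta_j$ be commuting $N\times N$ matrices. Using principal branches, put
$$\omega_{j,r}(z)=(1-rz/z_j)^{\boldsymbol\gamma_j}(1-rz_j/z)^{\boldsymbol\delta_j}\quad(0\le r\le1),\qquad \omega_j=\omega_{j,1}.$$
List the joint eigenvalues of all these pairs as $(\gamma_i,\delta_i)$, $1\le i\le M:=JN$. Let $\zeta_i$ be the point $z_j$ to which the index $i$ belongs. We assume throughout that $\operatorname{Re}(\gamma_i+\delta_i)>-1$. The usual root and jump parameters are $\alpha_i=(\gamma_i+\delta_i)/2$ and $\beta_i=(\gamma_i-\delta_i)/2$.

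**Definition.** A function $\varphi$ is a *Fisher–Hartwig symbol* if it is $C^\infty$ and invertible away from the $z_j$, and
$$\varphi=A_j\,\omega_j\,B_j\quad\text{near }z_j,$$
where $A_j,B_j$ are $C^\infty$ and invertible. These data form a *representation* $\varrho$ of $\varphi$. It is *diagonal* if all $\boldsymbol\gamma_j,\boldsymbol\delta_j$ are diagonal. It is *balanced* if the scalar loop $f=\det\varphi/\prod_j\det\omega_j$ has index zero.

Since $(1-z)/(1-1/z)=-z$, every representation can be made balanced. It suffices to adjoin a regular point with $\boldsymbol\gamma=-\boldsymbol\delta=\operatorname{diag}(k,0,\dots,0)$ for a suitable integer $k$. The class contains:

* all scalar Fisher–Hartwig symbols with $C^\infty$ regular part;
* all products $\varphi_0\prod_j(-z/z_j)^{\boldsymbol\beta_j}$, as in [BEV], with $\varphi_0$ a loop and arbitrary matrices $\boldsymbol\beta_j$;
* all $C^\infty$ matrix functions whose determinant has only zeros of finite order.

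For the last item, note that an entry of least vanishing order at $z_j$ divides all other entries as smooth germs. Gaussian elimination therefore gives $\varphi=A_j\operatorname{diag}((1-z/z_j)^{k_i})B_j$.

For a balanced representation put
$$g(\varrho)=g(f),\qquad \Omega(\varrho)=\sum_i\gamma_i\delta_i,\qquad \mathcal G(\varrho)=\prod_i\frac{G(1+\gamma_i)G(1+\delta_i)}{G(1+\gamma_i+\delta_i)},$$
where $G$ is the Barnes function. Let $\mathcal L=\{q\in\mathbb Z^M:\sum q_i=0\}$, and write
$$\zeta^q=\prod_i\zeta_i^{q_i},\qquad \Omega_q=\sum_i(\gamma_i+q_i)(\delta_i-q_i)=\sum_i\big(\alpha_i^2-(\beta_i+q_i)^2\big).$$
If $\varrho$ is diagonal and $q\in\mathcal L$, let $\varrho+q$ be the representation with exponents $(\gamma_i+q_i,\delta_i-q_i)$. The compensating factors $(-z/\zeta_i)^{-q_i}$ are absorbed into the $B_j$. This representation is balanced, with $g(\varrho+q)=\zeta^qg(\varrho)$ and $\Omega(\varrho+q)=\Omega_q$.

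A *regularization* of $\varrho$ is a family of loops $\varphi_r$, $r\uparrow1$, such that:

* $\varphi_r\to\varphi$ in $C^\infty$ on compact sets avoiding the $z_j$;
* $\varphi_r=A_{j,r}\omega_{j,r}B_{j,r}$ on a fixed arc around $z_j$, with $A_{j,r}\to A_j$ and $B_{j,r}\to B_j$ in $C^\infty$.

For example, take a cutoff $\chi=\chi(z/z_j)$ equal to $1$ near $z_j$, and replace $\varphi$ near $z_j$ by
$$A_j\exp\big((1-\chi)\log\omega_j+\chi\log\omega_{j,r}\big)B_j.\tag{1}$$

### 1.3 New results

**Theorem 1.** *Let $\varphi$ be a Fisher–Hartwig symbol with a balanced representation $\varrho$.*

**(a)** *The limit*
$$\tau(\varrho)=\lim_{r\uparrow1}(1-r^2)^{\Omega(\varrho)}\,W(\varphi_r)$$
*exists and does not depend on the regularization.*

**(b)** *To each balanced diagonal representation one can attach numbers $\tau_0=\tau,\tau_1,\tau_2,\dots$ such that, whenever $\varrho$ is diagonal,*
$$\boxed{\ \frac{D_n(\varphi)}{g(\varrho)^n}\sim\sum_{q\in\mathcal L}\zeta^{nq}\,n^{\Omega_q}\,\mathcal G(\varrho+q)\sum_{k\ge0}\frac{\tau_k(\varrho+q)}{n^k}.\ }\tag{2}$$

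**(c)** *For arbitrary commuting exponents there are polynomials $\mathcal P_{q,k}$, with $\mathcal P_{0,0}=\mathcal G(\varrho)\tau(\varrho)$, such that*
$$\frac{D_n(\varphi)}{g(\varrho)^n}\sim\sum_{q\in\mathcal L}\zeta^{nq}\,n^{\Omega_q}\sum_{k\ge0}\frac{\mathcal P_{q,k}(\log n)}{n^k}.$$

*Here $\sim$ means that, for every $L$, the finitely many terms with $\operatorname{Re}\Omega_q-k\ge-L$ approximate the left side with error $O(n^{-L})$.*

The theorem has the following consequences.

1. **Block Fisher–Hartwig formula.** Suppose $\nu=\max_{i,i'}|\operatorname{Re}(\beta_i-\beta_{i'})|<1$. Then $\operatorname{Re}(\Omega_q-\Omega_0)\le-2(1-\nu)$ for $q\ne0$. Hence $D_n(\varphi)=g^nn^{\Omega}(\mathcal G\tau+o(1))$, also in the presence of Jordan blocks.
2. **Block Basor–Tracy formula.** In general, the highest power of $n$ in (2) comes from the $q$ that minimize $\sum_i(\operatorname{Re}\beta_i+q_i)^2$.
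3. **Degenerate branches.** If some $\gamma_i+q_i$ or $\delta_i-q_i$ is a negative integer, then $\mathcal G(\varrho+q)=0$. That branch disappears from (2) to all orders.
4. **The scalar case.** Let $\varphi=f\prod\omega_j$, with Wiener–Hopf factorization $f=f_-g(f)f_+$. The strong Szegő theorem applied to $f\prod\omega_{j,r}$ gives the classical constant
$$\tau=W(f)\prod_jf_+(z_j)^{-\delta_j}f_-(z_j)^{-\gamma_j}\prod_{j\ne k}(1-z_k/z_j)^{-\gamma_j\delta_k}.$$
So (2) is the conjectured all-orders expansion.

For $N>1$ the constant $\tau$ can vanish, just as $W$ can. For positive symbols it does not.

**Theorem 2.** *Suppose $\varphi$ is positive definite away from the $z_j$, and $\varphi=A_j|1-z/z_j|^{2\boldsymbol\alpha_j}A_j^*$ near $z_j$, with $\boldsymbol\alpha_j$ real and diagonal. Then $\tau>0$ and*
$$D_n(\varphi)=g^n\,n^{\sum\alpha_i^2}\,\tau\prod_i\frac{G(1+\alpha_i)^2}{G(1+2\alpha_i)}\,\big(1+O(1/n)\big).$$
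*This applies to every $C^\infty$ symbol $\varphi\ge0$ whose determinant has only zeros of finite order.*

The last theorem carries the tau-function interpretation of [C, CGL] over to singular symbols. Let $\varphi$ be invertible and locally constant away from the $z_j$. Choose matrices $\boldsymbol\beta_j$ with $e^{2\pi i\boldsymbol\beta_j}=\varphi(z_j+0)^{-1}\varphi(z_j-0)$, and suppose $\sum\operatorname{tr}\boldsymbol\beta_j=0$. This gives a balanced representation with $\boldsymbol\gamma_j=-\boldsymbol\delta_j=\boldsymbol\beta_j$, constant $A_j$, and $B_j=(z/z_j)^{-\boldsymbol\beta_j}$.

Consider the following Riemann–Hilbert problem. Find $\Psi$, holomorphic and invertible off $\mathbb T$, with $\Psi(\infty)=I$, such that the inner and outer boundary values satisfy $\Psi_+=\Psi_-\varphi$. Near $z_j$ we require
$$\Psi=H_j(1-z/z_j)^{\boldsymbol\beta_j}B_j\ \ (|z|<1),\qquad \Psi=H_j(1-z_j/z)^{\boldsymbol\beta_j}A_j^{-1}\ \ (|z|>1),\tag{3}$$
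with $H_j$ holomorphic and invertible at $z_j$. Then $\Psi'\Psi^{-1}=\sum X_j/(z-z_j)$.

Let the $z_j$ move, keeping the $\boldsymbol\beta_j$ and the values of $\varphi$ fixed. Solvability is an open condition, and the $X_j$ solve the Schlesinger equations [JMU, FIKN]. The Jimbo–Miwa–Ueno tau function is defined by
$$\partial_{z_j}\log\tau_{\rm JMU}=\sum_{k\ne j}\frac{\operatorname{tr}X_jX_k}{z_j-z_k}.$$
Let $\tilde\Psi$ and $\tilde\tau_{\rm JMU}$ be the same objects for $\varphi^{\mathsf T}$, with exponents $(A_j\boldsymbol\beta_jA_j^{-1})^{\mathsf T}$.

**Theorem 3.** *Near any configuration at which $\Psi$ and $\tilde\Psi$ exist,*
$$\tau=c\,\prod_jz_j^{\operatorname{tr}\boldsymbol\beta_j^2}\;\tau_{\rm JMU}\,\tilde\tau_{\rm JMU},$$
*where $c\neq0$ is independent of the $z_j$.*

For a $2\times2$ symbol with four jumps, the two factors are Painlevé VI tau functions.

**Scope.** Non-commuting pairs $\boldsymbol\gamma_j,\boldsymbol\delta_j$ are not treated. We also require $A_j,B_j\in C^\infty$. Within its range of exponents, [BEV] allows less smoothness.

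**Method.** We enlarge the matrix size so that each singularity occupies its own block. The determinant is then an explicit product times a Fredholm determinant localized at the two ends of $[0,n)$. Order by order in $1/n$, the two ends interact through operators of finite rank, and these produce the branches. Comparison with pure singularities through operator determinants goes back to [B79, BS85, ES, E]. Products of near-identity loops are also used in [BEV].

## 2. Reduction to a Fredholm determinant

### 2.1 Separating the singularities

Put $\Phi=\varphi\oplus I_{M-N}$, so that $D_n(\Phi)=D_n(\varphi)$. Put $\Delta_r=\omega_{1,r}\oplus\dots\oplus\omega_{J,r}$ and $\Delta=\Delta_1$. Write $\Delta_r=\Delta_{+,r}\Delta_{-,r}$, where the two commuting factors collect the powers of $1-rz/z_j$ and of $1-rz_j/z$ respectively. Set $\Delta_\pm=\Delta_{\pm,1}$.

**Lemma 4.** *There are loops $A,B$ of index zero with $\Phi=A\Delta B$ and $g(A)g(B)=g(\varrho)$. For every regularization there are loops $A_r\to A$ and $B_r\to B$ in $C^\infty$ with $\varphi_r\oplus I=A_r\Delta_rB_r$.*

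*Proof.* Let $\sigma_j$ be the permutation matrix exchanging the first and $j$-th blocks. Then $\sigma_j\Delta\sigma_j=\omega_j\oplus\Delta_j'$, with $\Delta_j'$ smooth and invertible near $z_j$. Choose any smooth invertible $C_j$ of size $M-N$ near $z_j$.

Since $GL_M(\mathbb C)$ is connected, there is a loop $A$ equal to $(A_j\oplus C_j)\sigma_j$ near each $z_j$. A modification away from these points makes its index zero. Put $B=\Delta^{-1}A^{-1}\Phi$. Near $z_j$ we have
$$A=(A_j\oplus C_j)\sigma_j,\qquad B=\sigma_j\big(B_j\oplus(C_j\Delta_j')^{-1}\big).\tag{4}$$
So $B$ is a loop. Since $\det A\det B=f$, its index is zero and $g(A)g(B)=g(\varrho)$.

For the last claim take $A_r=A+\sum_j\chi_j\,((A_{j,r}-A_j)\oplus0)\sigma_j$, with cutoffs $\chi_j$ equal to $1$ near $z_j$. Define $B_r=\Delta_r^{-1}A_r^{-1}(\varphi_r\oplus I)$. Convergence near $z_j$ follows from the analogue of (4), and elsewhere it is immediate. ∎

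### 2.2 Conventions

We identify functions and distributions on $\mathbb T$ with their Fourier sequences. Symbols act by convolution, and $S$ is multiplication by $z$. Let $P_n,P_+,P_-$ be the projections onto the indices in $[0,n)$, $[0,\infty)$ and $(-\infty,0)$.

A matrix on $\mathbb Z\times\mathbb Z$ is *tempered of order $p$* if its entries are $O((1+|x|+|y|)^p)$. It is *rapid* if this holds for all negative $p$. We use the same words for sequences. Let $\mathcal H_s$ be the space with norm $\|e\|^2=\sum(1+|x|)^{-2s}|e(x)|^2$. Loops and coordinate projections are bounded on $\mathcal H_s$.

If $Z$ is tempered of order $p\ge0$ and $v$ is rapid, then $Zv$ is trace class on $\mathcal H_s$ for $s\ge p+1$. To see this, write $Zv$ as the sum of its columns. This also bounds the trace norm by the constant in the estimate for $Z$ times a seminorm of $v$. Consequently, entrywise convergence of $Z$ with a uniform bound of order $p$ gives trace-norm convergence of $Zv$ for $s\ge p+2$. The Fredholm determinants below are limits of finite sections, so they do not depend on $s$.

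Call a loop $a$ *triangular* if $a$ and $a^{-1}$ both have Fourier support in $k\ge0$, or both have it in $k\le0$. Then $T_n(a^{-1})$ is block triangular, and $D_n(a^{-1})=g(a)^{-n}$.

Every loop near $I$ is a product of two triangular loops that depend continuously on it and equal $I$ at $I$ [PS, Theorem 8.1.2]. The loops of index zero form a connected group. We may therefore fix factorizations
$$A=a_1\cdots a_t,\qquad B=b_1\cdots b_t$$
into triangular loops. For loops close to $A$ or $B$, we append two triangular factors close to $I$.

### 2.3 An exact formula

For a coordinate projection $P$, with $Q=I-P$, define
$$\mathcal A=Qa_1Q\cdots Qa_tQ,\qquad \mathcal B=Pb_t^{-1}P\cdots Pb_1^{-1}P,$$
$$U=B\mathcal B-P,\qquad V=A^{-1}\mathcal A-Q,\qquad w=U+V,\qquad v=QU+PV.$$
Each of $U,V,w,v$ is a noncommutative polynomial in $P$ and in loops. Each vanishes at $P=0$ and at $P=I$.

**Lemma 5.** *For any such polynomial $u$, the matrices $u_\pm=u(P_\pm)$ are rapid and depend continuously on the loops. Moreover*
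$$u(P_n)=u_++S^nu_-S^{-n}+\varepsilon_n,$$
*where $\varepsilon_n(x,y)=O((n+|x|+|y|)^{-p})$ for every $p$.*

*Proof.* Move every $P$ to the right and use $P^2=P$. This writes $u(P)$ as $u(I)P+u(0)Q=0$ plus a finite sum of terms $(\text{word})[P,a](\text{word})$, with $a$ a loop. The commutators $[P_\pm,a]$ are rapid. Multiplication by loops and by coordinate projections is continuous on rapid matrices, uniformly in the projection. This proves the first claim.

Next, $[P_n,a]=[P_+,a]+S^n[P_-,a]S^{-n}$. In the words around the first commutator, replace $P_n$ by $P_+$. Each error contains a rapid matrix cut off to rows or columns $\ge n$. It is therefore $O(n^{-p})$ in every seminorm, for every $p$. The second commutator is treated in the same way after conjugation by $S^n$, which costs only powers of $n$. ∎

Suppose $T_n(\Delta)$ is invertible, and let $R_n$ be its inverse extended by zero. Define
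$$Z_n=(I-\Delta)(R_n+R_n\Delta-I),\qquad Z^{ab}_n(x,y)=Z_n(a+x,b+y)\quad(a,b\in\{0,n\}).$$

**Proposition 6.** *Let $\Delta$ be any integrable symbol such that $T_n(\Delta)$ is invertible and $Z_n(x,y)=O((n+|x|+|y|)^p)$ for some $p$. Then, for all large $s$,*
$$D_n(A\Delta B)=g(A)^ng(B)^n\,D_n(\Delta)\,\det(I+\mathcal K_n),\tag{5}$$
*where, in trace norm on $\mathcal H_s\oplus\mathcal H_s$,*
$$\mathcal K_n=\begin{pmatrix}w_++Z_n^{00}v_+&Z_n^{0n}v_-\\ Z_n^{n0}v_+&w_-+Z_n^{nn}v_-\end{pmatrix}+O(n^{-s}).\tag{6}$$

*Proof.* Take $P=P_n$ and $\Phi=A\Delta B$. By the definitions,
$$A^{-1}(\Phi P+Q)(\mathcal B+Q)(P+\mathcal A)=\Delta P+Q+\Delta U+V.\tag{7}$$
We take the determinant of both sides.

On the left, $\det(\Phi P+Q)=D_n(\Phi)$ and $\det(\mathcal B+Q)=g(B)^{-n}$. Also $P+\mathcal A=\prod_k(P+Qa_kQ)$, and
$$P+QaQ=a\,(a^{-1}P+Q)(I-PaQ).$$
The last two factors are finite-rank perturbations of $I$, with determinants $D_n(a^{-1})$ and $1$. Conjugation by loops preserves determinants. So the left side of (7) has determinant $D_n(\Phi)g(A)^{-n}g(B)^{-n}$.

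On the right, $R_n\Delta P=P\Delta R_n=P$ gives $Z_nP=(I-\Delta)R_n$ and $Z_nQ=(I-\Delta)(R_n\Delta-I)$. Hence
$$(\Delta P+Q)^{-1}=I+Z_nP,\qquad(\Delta P+Q)^{-1}\Delta=I+Z_nQ.$$
So the right side of (7) has determinant $D_n(\Delta)\det(I+w(P_n)+Z_nv(P_n))$.

By Lemma 5, $w(P_n)+Z_nv(P_n)=E_0+E_nS^{-n}$. Here $E_n=S^nw_-+Z_nS^nv_-$, and $E_0$ is $w_++Z_nv_+$ plus the $\varepsilon_n$-terms. The identity $\det(I+XY)=\det(I+YX)$ gives (5), with
$$\mathcal K_n=\begin{pmatrix}E_0&E_n\\ S^{-n}E_0&S^{-n}E_n\end{pmatrix}.$$
The $\varepsilon_n$-terms are smaller than any power of $n$. The terms $S^nw_-$ and $S^{-n}w_+$ have trace norm $O(n^{-s})$, because $(1+|x\pm n|)^{-s}\le n^{-s}(1+|x|)^s$. This gives (6). ∎

The limits of the diagonal blocks will involve the matrices
$$Z_\pm=(\Delta_\pm^{-1}-\Delta_\mp)(P_\pm\Delta_\mp^{-1}-P_\mp\Delta_\pm).\tag{8}$$
Here $\Delta_+^{\pm1}$ and $\Delta_-^{\pm1}$ stand for their power series in $z$ and in $1/z$ respectively. The second factor in (8) has finitely supported columns. So $Z_\pm$ is a well-defined tempered matrix, and it is entire in the exponents. Put
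$$\mathcal K_\infty=(w_++Z_+v_+)\oplus(w_-+Z_-v_-).$$

## 3. One pure singularity

Let $d=(1-z)^\gamma(1-1/z)^\delta$ be scalar, with $\operatorname{Re}(\gamma+\delta)>-1$ and $\gamma,\delta\notin\mathbb Z$. Write $Y_n\approx\sum_kY^{(k)}n^{-k}$ if the $Y^{(k)}$ are tempered and, for every $L$, there are $C,p$ with
$$\Big|Y_n(x,y)-\sum_{k<L}Y^{(k)}(x,y)\,n^{-k}\Big|\le Cn^{-L}(1+|x|+|y|)^p.$$

**Proposition 7.** *For the symbol $d(z/\zeta)$, $\zeta\in\mathbb T$, all $T_n$ are invertible and $Z_n(x,y)=O((n+|x|+|y|)^p)$ for some $p$. Put*
$$\xi^+=\frac{\Gamma(1+\gamma)}{\Gamma(\delta)}\,\zeta^nn^{\delta-\gamma-1},\qquad \xi^-=\frac{\Gamma(1+\delta)}{\Gamma(\gamma)}\,\zeta^{-n}n^{\gamma-\delta-1}.$$
*The four matrices $Z_n^{00}$, $Z_n^{nn}$, $Z_n^{0n}/\xi^+$ and $Z_n^{n0}/\xi^-$ have expansions in the sense of $\approx$, locally uniformly in $\gamma,\delta$. Moreover:*

1. *The coefficients are entire in $\gamma,\delta$, with locally uniform tempered bounds.*
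2. *The leading coefficients of $Z_n^{00}$ and $Z_n^{nn}$ are $Z_+$ and $Z_-$.*
3. *In the other two expansions, the $k$-th coefficient has finite rank, bounded in terms of $k$ alone.*

*Proof.* The rotation by $\zeta$ multiplies $Z_n(x,y)$ by $\zeta^{y-x}$, so we may take $\zeta=1$. A tilde will denote the interchange of $\gamma$ and $\delta$. The Fourier coefficients of $d$ are
$$d_x=\frac{(-1)^x\,\Gamma(1+\gamma+\delta)}{\Gamma(1+\gamma-x)\Gamma(1+\delta+x)}=\tilde d_{-x}.$$
Therefore
$$Z_n(x,y)=\tilde Z_n(n-1-x,\,n-1-y).\tag{9}$$

**Biorthogonal polynomials.** Let $\mu_a(k)=(a+1)_k/k!$, the coefficient of $z^k$ in $(1-z)^{-a-1}$. Following Askey [A], put
$$p_m(x)=\frac{\mu_\gamma(x)\,\mu_{\delta-1}(m-x)}{\mu_\gamma(m)}\quad(0\le x\le m),\tag{10}$$
and $p_m(x)=0$ otherwise. Then $p_m(m)=1$. Comparing ratios of consecutive terms gives
$$(dp_m)(x)=\sum_kd_{x-k}\,p_m(k)=d_x\,\frac{(\delta)_m}{(1+\gamma)_m}\;{}_3F_2\!\left({-m,\ 1+\gamma,\ -\delta-x\atop 1+\gamma-x,\ 1-\delta-m};1\right).$$
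By the Pfaff–Saalschütz theorem, the series equals $(-x)_m(1+\gamma+\delta)_m/\big((1+\gamma-x)_m(\delta)_m\big)$. Hence $(dp_m)(x)=0$ for $0\le x<m$. For $k\ge0$ we obtain
$$(dp_m)(m+k)=h_m\,\mu_{-\gamma-1}(k)\frac{\mu_\delta(m)}{\mu_\delta(m+k)},\qquad h_m=\frac{m!\,\Gamma(m+1+\gamma+\delta)}{\Gamma(m+1+\gamma)\Gamma(m+1+\delta)},\tag{11}$$
$$(dp_m)(-1-k)=-\frac{\Gamma(1+\gamma)}{\Gamma(\delta)}\,\mu_{-\delta}(k)\,\frac{\Gamma(m+1+\gamma+\delta)}{\Gamma(m+1+\gamma)}\,\frac{\Gamma(m+k+1)}{\Gamma(m+k+2+\gamma)}.\tag{12}$$
We also rewrite (10) as
$$p_m(x)=\frac{\Gamma(1+\gamma)}{\Gamma(\delta)}\,\mu_\gamma(x)\,\frac{\Gamma(m-x+\delta)}{\Gamma(m-x+1)}\,\frac{\Gamma(m+1)}{\Gamma(m+1+\gamma)}.\tag{13}$$

The vectors $p_m,\tilde p_m$ biorthogonalize $T_n(d)$. Thus $R_n=\sum_{m<n}p_m\tilde p_m^{\mathsf T}/h_m$, and we recover the formula of [BS85]:
$$D_n(d)=\prod_{m<n}h_m=\frac{G(1+\gamma)G(1+\delta)}{G(1+\gamma+\delta)}\cdot\frac{G(n+1)G(n+1+\gamma+\delta)}{G(n+1+\gamma)G(n+1+\delta)}\ne0.\tag{14}$$

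**A formula for $Z_n$.** Put $u_m=p_m-dp_m$. For $y\ge n$, the $y$-th column of $R_nd-I$ equals that of $(R_n-R_{y+1})d$. Therefore
$$Z_n(x,y)=\begin{cases}\displaystyle\ \ \sum_{m=y}^{n-1}u_m(x)\,\tilde p_m(y)/h_m,&0\le y<n,\\[3mm] \displaystyle-\sum_{m=n}^{y}u_m(x)\,(\tilde d\tilde p_m)(y)/h_m,&y\ge n.\end{cases}\tag{15}$$
By Stirling's formula, every factor here is polynomially bounded in $m,x,y$. Together with (9), this proves the stated bound on $Z_n$.

**The expansions.** By (9) it suffices to treat $Z_n^{nn}$ and $Z_n^{0n}$. First let $|x|,|y|\le n/4$. In (15) for the column $n+y$, put $m=n+l$. Then $l$ runs over $y\le l\le-1$ or over $0\le l\le y$. This range does not depend on $n$. In the two cases, the factor multiplying $u_{n+l}$ is
$$\mu_{\gamma-1}(l-y)\frac{\mu_\delta(n+y)}{\mu_\delta(n+l)\,h_{n+l}}\qquad\text{or}\qquad-\mu_{-\delta-1}(y-l)\frac{\mu_\gamma(n+l)}{\mu_\gamma(n+y)}.\tag{16}$$
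For real $|t|\le n/2$, Stirling's expansion gives
$$\frac{\Gamma(n+t+a)}{\Gamma(n+t+b)}=n^{a-b}\Big(\sum_{k<L}\pi_k(t,a,b)\,n^{-k}+O\big((1+|t|)^Ln^{-L}\big)\Big),\tag{17}$$
with polynomials $\pi_k$ and $\pi_0=1$, locally uniformly in $a,b$.

Consider (16), and also $u_{n+l}(n+x)$ as given by (10) and (11). Each term is an $n$-independent coefficient $\mu$ times a product of ratios (17) whose powers of $n$ cancel. Summing over $l$ gives the expansion of $Z_n^{nn}$, with entire tempered coefficients. In the leading term all these products are replaced by $1$. Then $u_{n+l}(n+x)$ becomes the coefficient of $z^{x-l}$ in $(1-1/z)^{-\delta}-(1-z)^\gamma$. The factor (16) becomes the coefficient of $z^{l-y}$ in $(1-z)^{-\gamma}$ or in $-(1-1/z)^\delta$. The sum over $l$ is exactly $Z_-(x,y)$.

For $Z_n^{0n}$, apply (17) to (12) and (13). This expands $u_{n+l}(x)/\xi^+$ in powers of $1/n$. Each coefficient is a polynomial in $l$ whose coefficients are tempered functions of $x$, entire in $\gamma,\delta$. Neither (16) nor the range of $l$ involves $x$. After summation over $l$, each coefficient is therefore a finite sum of products of a function of $x$ and a function of $y$. This proves the rank statement.

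Finally, suppose $|x|>n/4$ or $|y|>n/4$. Then the required remainder estimates follow from the polynomial bound on $Z_n$ and the inequality $1\le4^Ln^{-L}(1+|x|+|y|)^L$. ∎

## 4. Proof of Theorem 1

### Part (a)

We prove that
$$\tau(\varrho)=\det(I+\mathcal K_\infty).\tag{18}$$
Fix $r<1$. We use the Gohberg–Feldman finite section theorem [BS06]. It states that if $\psi$ is continuous and both $T(\psi)$ and $T(\psi(1/z))$ are invertible, then $T_n(\psi)^{-1}$ is uniformly bounded for large $n$ and converges strongly to $T(\psi)^{-1}$.

This applies to $\Delta_r$, which is a product of two commuting triangular loops. Strongly on $\ell^2$, we get
$$R_n\to\Delta_{+,r}^{-1}P_+\Delta_{-,r}^{-1},\qquad S^{-n}R_nS^n\to\Delta_{-,r}^{-1}P_-\Delta_{+,r}^{-1}.$$
So the $Z_n$ are uniformly bounded, and $Z_n^{00},Z_n^{nn}$ converge strongly to the matrices (8) formed from $\Delta_r$. It follows that $Z_n^{n0}=S^{-n}Z_n^{00}$ and $Z_n^{0n}=S^nZ_n^{nn}$ tend to zero entrywise. Letting $n\to\infty$ in Proposition 6 for $A_r\Delta_rB_r$ gives
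$$W(\varphi_r)=W(\Delta_r)\det(I+\mathcal K_\infty(r)).$$

The exponents can be simultaneously triangularized. The scalar strong Szegő theorem then gives
$$W(\Delta_r)=\prod_i\exp\sum_{k\ge1}\frac{\gamma_i\delta_ir^{2k}}k=(1-r^2)^{-\Omega}.$$
As $r\uparrow1$, the matrices (8) converge entrywise with uniform tempered bounds. The rapid matrices $w_\pm,v_\pm$ converge by Lemmas 4 and 5. So $\mathcal K_\infty(r)\to\mathcal K_\infty$ in trace norm. This proves (18) and part (a).

### Part (b)

Keep $A,B$ fixed, and put $g=g(A)g(B)$. Let the exponents of the diagonal symbol $\Delta$ vary in the domain $\mathcal D=\{\operatorname{Re}(\gamma_i+\delta_i)>-1\text{ for all }i\}$. Let $\mathcal D'\subset\mathcal D$ be the subset on which no exponent is an integer.

**Step 1: existence of an expansion.** Fix a compact subset of $\mathcal D'$. Choose an integer $c\ge0$ such that all $\xi_i^\pm=O(n^c)$ on it. Apply Proposition 7 to each diagonal entry of $\Delta$, and substitute in (6). For every $L>c$ there is an $s$ such that, in trace norm,
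$$\mathcal K_n=\mathcal K_\infty+\sum_{1\le k<L}n^{-k}F_k+\sum_{i,\pm}\ \sum_{0\le k<L}\xi_i^\pm n^{-k}F_{i,k}^\pm+O(n^{c-L}).\tag{19}$$
The coefficient operators are entire in the exponents. The $F_k$ are block diagonal. The $F_{i,k}^+$ and $F_{i,k}^-$ have finite rank, and lie in the upper right and lower left block respectively.

Call a term $\xi_i^\pm n^{-k}F_{i,k}^\pm$ *large* if $k\le c$. The ranks of the large terms add up to at most a number $R$ that is independent of $L$. All other terms of $\mathcal K_n-\mathcal K_\infty$ are $O(1/n)$. The function
$$\det\Big(I+\mathcal K_\infty+\sum_{\text{large}}t_{i,k}^\pm F_{i,k}^\pm+X\Big)$$
is a polynomial of degree at most $R$ in the $t_{i,k}^\pm$. Its coefficients are entire functions of the trace class operator $X$, bounded on bounded sets. Expand them by Taylor's formula at $X=0$ to order $L$, and drop the remainder in (19). The total error is $O(n^{cR+c-L})$.

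Since $L$ is arbitrary, $\det(I+\mathcal K_n)$ has an asymptotic expansion, uniformly on the compact set. It is obtained by expanding the determinant formally in $1/n$ and the $\xi_i^\pm$. Only finitely many terms exceed any given power of $n$. The coefficient of each monomial is a finite sum of Taylor coefficients of the determinant, so it is entire in the exponents.

Conjugation by $\operatorname{diag}(\lambda I,I)$ multiplies every $\xi_i^\pm$ by $\lambda^{\pm1}$. Hence only monomials of equal total degree in the $\xi_i^+$ and the $\xi_i^-$ occur. Also $\xi_i^+\xi_i^-=\gamma_i\delta_in^{-2}$. Each monomial therefore reduces to a multiple of
$$n^{-k}\prod_i\big(\xi_i^{\operatorname{sgn}q_i}\big)^{|q_i|},\qquad q\in\mathcal L,\ k\ge0.$$
Only finitely many monomials reduce to a given pair $(q,k)$.

By (14) and the asymptotic expansion of the Barnes function, $D_n(\Delta)\sim\mathcal Gn^\Omega(1+\sum_{k\ge1}e_kn^{-k})$, with $e_k$ polynomial in the exponents. Substituting in (5), we obtain
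$$\frac{D_n(A\Delta B)}{g^n}\sim\sum_{q\in\mathcal L}\ \sum_{k\ge-|q|^2}c_{q,k}\,\zeta^{nq}\,n^{\Omega_q-k},\tag{20}$$
locally uniformly on $\mathcal D'$, with holomorphic coefficients $c_{q,k}$. For $q=0$ no Gamma factors remain. Thus
$$c_{0,k}=\mathcal G\,\tau_k,\qquad \tau_k\text{ entire},\qquad\tau_0=\det(I+\mathcal K_\infty).\tag{21}$$
This defines the numbers $\tau_k$. By (18), $\tau_0=\tau$.

**Step 2: the other branches.** Call the exponents *generic* if $\sum q_i(\delta_i-\gamma_i)\notin\mathbb Z$ for all nonzero $q\in\mathcal L$. Such points are dense in $\mathcal D'$. At a generic point the numbers $\Omega_q-k$ are distinct, and we claim that the coefficients in (20) are unique.

Otherwise, subtract two such expansions and keep the nonzero terms of largest real exponent. This gives a nontrivial finite sum $\sum c_a\eta_a^nn^{i\theta_a}$ that tends to zero, with $|\eta_a|=1$ and distinct real $\theta_a$. The logarithmic mean of its squared modulus is $\sum|c_a|^2$, because $\sum_{n\le n_0}\eta^nn^{i\theta-1}$ is bounded for $|\eta|=1$ and real $\theta\ne0$. This is a contradiction.

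Now fix $q\in\mathcal L$ and write $A\Delta B=A\Delta^{(q)}B^{(q)}$. Here $\Delta^{(q)}$ has exponents $(\gamma_i+q_i,\delta_i-q_i)$, and $B^{(q)}=\operatorname{diag}((-z/\zeta_i)^{-q_i})B$. This is the factorization of Lemma 4 for $\varrho+q$.

Step 1 applied to this factorization gives a second expansion of the same sequence. Its zero branch is the branch $q$ of (20). By uniqueness and (21),
$$c_{q,k}=0\quad(k<0),\qquad c_{q,k}=\mathcal G(\varrho+q)\,\tau_k(\varrho+q)\quad(k\ge0).$$
These identities hold at generic points, and by continuity on all of $\mathcal D'$. This proves (2) locally uniformly on $\mathcal D'$.

**Step 3: integer exponents.** The determinant $D_n(A\Delta B)$ and every term of (2) are holomorphic on $\mathcal D$. Each point of $\mathcal D$ is the center of a closed polydisc in $\mathcal D$ whose distinguished boundary lies in $\mathcal D'$. On that boundary, a sufficiently long partial sum of (2) has error $O(n^{-L})$, uniformly. The maximum principle gives the same bound at the center.

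**Step 4: independence of choices.** It remains to see that $\tau_k(\varrho)$ does not depend on the choice of $A$ or of the triangular factors. For generic exponents in $\mathcal D'$ this follows from uniqueness. In general, perturb the exponents to such values, keeping $A_j,B_j$ and changing $\varphi$ with a cutoff as in (1). For each fixed choice of $A$, the loop $B$ changes by a small amount in $C^\infty$. By Lemma 5, $\tau_k$ is continuous in $B$ and the exponents, so the independence passes to the limit.

### Part (c)

The variety of pairs of commuting matrices is irreducible [MT]. The pairs whose first matrix has a repeated eigenvalue form a proper subvariety. By curve selection, there are holomorphic arcs of commuting pairs $(\boldsymbol\gamma_j(\lambda),\boldsymbol\delta_j(\lambda))$ that pass through the given pairs at $\lambda=0$, such that $\boldsymbol\gamma_j(\lambda)$ has simple spectrum for small $\lambda\ne0$.

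After replacing $\lambda$ by a power of itself, the joint eigenvalues are holomorphic at $0$, and the rank-one spectral projections $\Pi_i(\lambda)$ are meromorphic there. After adding a generic multiple of $\lambda I$ to the matrices, no eigenvalue is an integer for small $\lambda\ne0$.

Keep $A,B$ fixed. For $\lambda\neq0$, the symbol $\Delta(\lambda)$ is conjugate to a diagonal symbol by a matrix independent of $z$. Hence $Z_n=\sum_iZ_n^{(i)}\Pi_i(\lambda)$, where the $Z_n^{(i)}$ are the scalar kernels of Proposition 7. So (19) and (20) hold uniformly on a small circle $|\lambda|=\epsilon$. By Step 2, only $k\ge0$ occurs in (20).

By (8), $\mathcal K_\infty(\lambda)$ is holomorphic at $0$. The other operators in (19) are meromorphic there. Each $c_{q,k}(\lambda)$ is a finite sum of Taylor coefficients of the determinant, multiplied by meromorphic scalar factors. These Taylor coefficients are multilinear in the operators $F_k,F_{i,k}^\pm$. Hence $c_{q,k}$ is meromorphic at $0$.

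Now apply Cauchy's formula to the holomorphic function $D_n(A\Delta(\lambda)B)$. This gives the stated expansion, with
$$\mathcal P_{q,k}(t)=\operatorname*{Res}_{\lambda=0}\ \lambda^{-1}c_{q,k}(\lambda)\,e^{t(\Omega_q(\lambda)-\Omega_q(0))},$$
which is a polynomial in $t$. The function $c_{0,0}=\mathcal G\det(I+\mathcal K_\infty)$ is holomorphic at $0$. So $\mathcal P_{0,0}=\mathcal G\tau$ by (18). ∎

## 5. Proof of Theorem 2

**Lemma 8.** *If $\tau=0$, there is a nonzero $C^\infty$ function $\eta:\mathbb T\to\mathbb C^M$ such that, for one choice of sign,*
$$B^{-1}\Delta_\pm^{-1}\eta\in\operatorname{ran}P_\pm,\qquad A\Delta_\mp\eta\in\operatorname{ran}P_\mp,$$
*as tempered sequences.*

*Proof.* By (18), one of the two blocks of $I+\mathcal K_\infty$ has a nontrivial kernel. The two cases are symmetric. So let $P=P_+$, $Q=P_-$, and suppose $(I+w_++Z_+v_+)e=0$ with $e\ne0$.

The sequences $e_1=U_+e$ and $e_2=V_+e$ are rapid. So is
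$$\eta=Q\Delta_+Qe_1-P\Delta_-^{-1}Pe_2,$$
because its entry at $x$ involves only entries of $e_1,e_2$ at distance at least $|x|$ from $0$. We have $Q\Delta_+^{\pm1}P=0$ and $P\Delta_-^{\pm1}Q=0$. Together with (8), this gives
$$e+e_1+e_2=\Delta_+^{-1}\eta-\Delta_-\eta,\qquad Q\Delta_+^{-1}\eta=Qe_1,\qquad P\Delta_-\eta=-Pe_2.$$
Projecting the first identity by $P$ and by $Q$, and using the other two, we get
$$\Delta_+^{-1}\eta=Pe+e_1=B\mathcal Be,\qquad-\Delta_-\eta=Qe+e_2=A^{-1}\mathcal Ae.$$
These are the required inclusions.

For a triangular loop $a$, the operator $PaP$ is invertible on $\operatorname{ran}P$, with inverse $Pa^{-1}P$. The same holds for $Q$. So $\mathcal A+\mathcal B$ is injective, and $\eta\ne0$. ∎

*Proof of Theorem 2.* We first arrange that $B=A^*$. In Lemma 4 take $C_j=(\Delta_j')^{-1/2}$. Then
$$C=\Delta^{-1/2}A^{-1}\Phi(A^*)^{-1}\Delta^{-1/2}$$
is a positive definite loop, equal to $I$ near every $z_j$. Replace $A$ by $A\Delta^{1/2}C^{1/2}\Delta^{-1/2}$. This changes neither its index nor its germs at the $z_j$, and it gives $\Phi=A\Delta A^*$.

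Suppose $\tau=0$. Take $\eta$ from Lemma 8, say with the upper sign. Put
$$x_r=B^{-1}\Delta_{+,r}^{-1}\eta,\qquad y_r=A\Delta_{-,r}\eta.$$
Since $\Delta_{-,r}^*=\Delta_{+,r}$, we have $y_r^*x_r=|\eta|^2$ pointwise for $r<1$. The sequences $x_r,y_r$ satisfy uniform tempered bounds. Also
$$P_-x_r=(P_-B^{-1}P_+)\Delta_{+,r}^{-1}\eta+P_-B^{-1}(P_-\Delta_{+,r}^{-1}\eta).$$
The matrix $P_-B^{-1}P_+$ is rapid, and $P_-\Delta_{+,r}^{-1}\eta$ converges as a rapid sequence when $r\uparrow1$. So $P_-x_r\to P_-x_1=0$ as a rapid sequence. In the same way $P_+y_r\to0$. Parseval's identity now gives
$$\|\eta\|^2=\langle P_-x_r,y_r\rangle+\langle x_r,P_+y_r\rangle\to0,$$
a contradiction.

Thus $\tau\neq0$, and $\tau>0$ follows from $D_n(\varphi)>0$. The error term follows from (2), since $\Omega_q\le\Omega_0-2$ for $q\ne0$.

Finally, let $\varphi\ge0$ be smooth, with $\det\varphi$ having only zeros of finite order. Since $|\varphi_{ab}|^2\le\varphi_{aa}\varphi_{bb}$, the least vanishing order at $z_j$ is attained on the diagonal, and it is even. Hermitian Gaussian elimination then gives the required local form. ∎

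## 6. Proof of Theorem 3

Use the regularization (1). On a small arc $I_j$ around $z_j$, the loop $\varphi_r$ is a function of $z/z_j$. Outside these arcs it is locally constant.

**Factorizing $\varphi_r$.** Take small discs around the $z_j$ that meet $\mathbb T$ only where $\chi=1$. Define $\Psi_r^0=\Psi$ outside the discs. Inside them, define $\Psi_r^0$ by (3), with $1-z/z_j$ and $1-z_j/z$ replaced by $1-rz/z_j$ and $1-rz_j/z$. Inside the discs, $\Psi_r^0$ has exactly the jump $\varphi_r$.

The correction to $\Psi_r^0$ must solve a Riemann–Hilbert problem on the disc boundaries and on the parts of the $I_j$ outside the discs. Its jumps tend uniformly to $I$. By the small-norm theorem [FIKN, Chapter 8], for $r$ near $1$ there is a factorization $\varphi_r=\Psi_{r,-}^{-1}\Psi_{r,+}$. Moreover $\Psi_r\to\Psi$ away from the discs and arcs, locally uniformly in the configuration.

The same argument applies to $\varphi_r^{\mathsf T}$. With $\Theta=\tilde\Psi_r^{\mathsf T}$, it gives $\varphi_r=\Theta_+\Theta_-^{-1}$.

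**Differentiating.** For a parameter $t$, Widom's variational formula ([W74], in the form given in [CGL, §2.1]) states that
$$\partial_t\log W(\varphi_r)=\frac1{2\pi i}\oint_{\mathbb T}\operatorname{tr}\Big[\varphi_r^{-1}\partial_t\varphi_r\,\big(\Psi_{r,+}^{-1}\Psi_{r,+}'+\Theta_-'\Theta_-^{-1}\big)\Big]dz.$$
Put $X=\Psi_r'\Psi_r^{-1}$, $Y=\Theta^{-1}\Theta'$ and $F=\frac12\operatorname{tr}(X^2+Y^2)$. The function $F$ is holomorphic off the arcs $I_j$. We have
$$\varphi_r^{-1}\varphi_r'=\Psi_{r,+}^{-1}(X_+-X_-)\Psi_{r,+}=\Theta_-(Y_+-Y_-)\Theta_-^{-1}.$$
In particular $\operatorname{tr}(X_+-X_-)^2=\operatorname{tr}(Y_+-Y_-)^2$. Therefore
$$\operatorname{tr}\Big[\varphi_r^{-1}\varphi_r'\big(\Psi_{r,+}^{-1}\Psi_{r,+}'+\Theta_-'\Theta_-^{-1}\big)\Big]=\operatorname{tr}(X_+-X_-)X_++\operatorname{tr}(Y_+-Y_-)Y_-=F_+-F_-.$$
Now $z_j\partial_{z_j}\varphi_r$ equals $-z\varphi_r'$ on $I_j$ and vanishes elsewhere. Hence
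$$z_j\partial_{z_j}\log W(\varphi_r)=\frac1{2\pi i}\oint zF(z)\,dz,$$
where the contour runs counterclockwise around $I_j$ and the $j$-th disc. As $r\uparrow1$, the right side converges locally uniformly to the residue at $z_j$, which is
$$\operatorname{tr}\boldsymbol\beta_j^2+z_j\partial_{z_j}\log(\tau_{\rm JMU}\tilde\tau_{\rm JMU}).$$
Integrating and using Theorem 1(a) gives the formula of Theorem 3, with some constant $c$.

**The constant is nonzero.** Suppose $\tau=0$. Take $\eta$ from Lemma 8, first with the upper sign. Then $x=B^{-1}\Delta_+^{-1}\eta$ extends holomorphically inside $\mathbb T$. The function $y=A\Delta_-\eta$ extends holomorphically outside $\mathbb T$ and vanishes at $\infty$. Away from the $z_j$, both are smooth up to $\mathbb T$ and satisfy $y=\Phi x$.

Define $E=(\Psi\oplus I)x$ inside $\mathbb T$ and $E=(\Psi\oplus I)y$ outside. Then $E$ is holomorphic away from the $z_j$. Since $x,y$ are tempered, $E=O(\operatorname{dist}(z,\mathbb T)^{-p})$ near $\mathbb T$ for some $p>0$. Apply the sub-mean value inequality to $|E|^{1/(2p)}$ on the disc with center $z$ and radius $|z-z_j|/2$. It gives $E=O(|z-z_j|^{-p})$, so $E$ has at most a pole at $z_j$.

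By (3) and (4), $E$ is bounded on $\mathbb T$ near $z_j$. So the singularity is removable. Since $E(\infty)=0$, Liouville's theorem gives $E=0$. Hence $\eta=0$, a contradiction.

For the lower sign, apply the same argument to $\big((\tilde\Psi^{\mathsf T})^{-1}\oplus I\big)A\Delta_+\eta$ inside $\mathbb T$ and $\big((\tilde\Psi^{\mathsf T})^{-1}\oplus I\big)B^{-1}\Delta_-^{-1}\eta$ outside. ∎

## References

[A] R. Askey, Discussion of Szegő's paper "Beiträge zur Theorie der Toeplitzschen Formen", in *Gabor Szegő: Collected Papers*, vol. 1, Birkhäuser, 1982.

[B78] E. Basor, Asymptotic formulas for Toeplitz determinants, *Trans. Amer. Math. Soc.* 239 (1978).

[B79] E. Basor, A localization theorem for Toeplitz determinants, *Indiana Univ. Math. J.* 28 (1979).

[BEV] E. Basor, T. Ehrhardt, J. A. Virtanen, Asymptotics of block Toeplitz determinants with piecewise continuous symbols, *Comm. Pure Appl. Math.* 78 (2025); arXiv:2307.00825.

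[BT] E. Basor, C. Tracy, The Fisher–Hartwig conjecture and generalizations, *Physica A* 177 (1991).

[BS85] A. Böttcher, B. Silbermann, Toeplitz matrices and determinants with Fisher–Hartwig symbols, *J. Funct. Anal.* 63 (1985).

[BS06] A. Böttcher, B. Silbermann, *Analysis of Toeplitz Operators*, 2nd ed., Springer, 2006.

[C] M. Cafasso, Block Toeplitz determinants, constrained KP and Gelfand–Dickey hierarchies, arXiv:0711.2248.

[CGL] M. Cafasso, P. Gavrylenko, O. Lisovyy, Tau functions as Widom constants, *Comm. Math. Phys.* 365 (2019); arXiv:1712.08546.

[DIK] P. Deift, A. Its, I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher–Hartwig singularities, *Ann. of Math.* 174 (2011).

[E] T. Ehrhardt, A status report on the asymptotic behavior of Toeplitz determinants with Fisher–Hartwig singularities, *Oper. Theory Adv. Appl.* 124 (2001).

[ES] T. Ehrhardt, B. Silbermann, Toeplitz determinants with one Fisher–Hartwig singularity, *J. Funct. Anal.* 148 (1997).

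[FIKN] A. Fokas, A. Its, A. Kapaev, V. Novokshenov, *Painlevé Transcendents: The Riemann–Hilbert Approach*, AMS, 2006.

[IA] D. Ivanov, A. Abanov, Fisher–Hartwig expansion for Toeplitz determinants and the spectrum of a single-particle reduced density matrix for one-dimensional free fermions, arXiv:1306.5017.

[IAC] D. Ivanov, A. Abanov, V. Cheianov, Counting free fermions on a line: a Fisher–Hartwig asymptotic expansion for the Toeplitz determinant in the double-scaling limit, arXiv:1112.2530.

[JMU] M. Jimbo, T. Miwa, K. Ueno, Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I, *Physica D* 2 (1981).

[K] K. K. Kozlowski, Truncated Wiener–Hopf operators with Fisher–Hartwig singularities, arXiv:0805.3902.

[MT] T. Motzkin, O. Taussky, Pairs of matrices with property L. II, *Trans. Amer. Math. Soc.* 80 (1955).

[PS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.

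[W73] H. Widom, Toeplitz determinants with singular generating functions, *Amer. J. Math.* 95 (1973).

[W74] H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants, *Adv. Math.* 13 (1974).

[W76] H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants II, *Adv. Math.* 21 (1976).
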